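\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmq}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eg}{\mathfrak{g}}
\newcommand{\ep}{\mathfrak{p}}
\newcommand{\NF}{\operatorname{NF}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\gr}{\operatorname{Gr}}
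\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Grass}{\operatorname{Grass}}

\begin{document}
\title{A Mordell--Weil Theorem for Multivalued Normal Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\noindent\textbf{Summary:} We show that, under a pointwise condition on the derivative of the period map, the normal functions of a variation of Hodge structure on all ramified covers of the base together form a group of finite rank. The rank is bounded in terms of a single Hodge number, and one unramified cover suffices to define all of them up to torsion. As an application, the theorems of Green--Voisin and Nori on Abel--Jacobi maps of very general hypersurfaces and abelian varieties are shown to hold over fields of bounded transcendence degree.
}

\section{Introduction}\label{sec:intro}

\subsection{Overview}
Let $f:\mathcal X\to S$ be a smooth projective family of complex varieties. A homologically trivial cycle of codimension $p$ on a very general fiber need not extend over $S$. It extends over some cover $S'$ of $S$, whose degree and branch locus depend on the cycle. Its Abel--Jacobi invariants then form a normal function on $S'$, that is, an extension
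\begin{equation}\label{eqn:ext}
0\to\bV\to\mathbb E\to\Q(0)\to0
\end{equation}
of admissible variations of mixed Hodge structure, where $\bV$ is a direct summand of $R^{2p-1}f_*\Q(p)$. We think of it as a \emph{multivalued} normal function on $S$.

On any one cover, normal functions modulo constants embed in $H^1(S',\bV)$, and so they have finite rank. This is the Hodge theoretic form of the Mordell--Weil theorem. It says nothing about the cycles on a fiber, for which all covers must be treated at once. For an abelian variety, the group of points over an algebraic closure of $\C(S)$ has infinite rank. In this article we show that for a large class of intermediate Jacobians the Mordell--Weil theorem \emph{remains true over the algebraic closure}, with a uniform bound for the rank.

\subsection{Earlier Work}
The Abel--Jacobi image has infinite rank modulo algebraic equivalence for the very general quintic threefold \cite{clemens}, abelian threefold \cite{nori1} and non-rigid Calabi--Yau threefold \cite{voisin1}.

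Upper bounds have come from the infinitesimal invariant of Griffiths \cite{griffiths}. Green and Voisin \cite{green} used it to show that the Abel--Jacobi image of a very general hypersurface in $\bP^{2p}$ of degree $d\ge2+4/(p-1)$ is torsion. Nori's connectivity theorem \cite{nori2} extends this to other ambient varieties; see Green and M\"uller-Stach \cite{gms}. Nori \cite[\S7.5]{nori2} also treated abelian varieties of dimension $g\ge4$, and Keast and Kerr \cite{kk} other locally symmetric families. All of these results require the Koszul complexes of the variation to be computed in degree one, and concern complete or very large families. For unramified covers there are topological methods as well, as in Hain's classification of normal functions on moduli spaces of curves with level structure \cite{hain}.

We do not ask the infinitesimal invariants to vanish. Instead we regard horizontality as an overdetermined system of linear differential equations and show that it is of finite type in the classical sense \cite{spencer}. For another use of $\mathcal D$-modules in the study of normal functions, see \cite{schnell}.

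\subsection{Non-Characteristic Variations}
Let $\bV$ be a polarizable variation of Hodge structure of weight $-1$ on $S$, and put $V^j_s=\gr^j_FV_{\C,s}$. The derivative of the period map gives commuting operators
\[
\theta_t:V^j_s\to V^{j-1}_s,\qquad t\in T_sS .
\]

\begin{dfn}\label{dfn:nc}
The variation $\bV$ is \emph{non-characteristic at $s$} if no nonzero vector of $V^{-1}_s$ is annihilated by a hyperplane of $T_sS$; equivalently,
\[
\dim\{\theta_tv\mid t\in T_sS\}\ge2\qquad\text{for all }0\ne v\in V^{-1}_s .
\]
Such points form a Zariski open subset $S^\circ\subset S$. We call $\bV$ \emph{non-characteristic} if $S^\circ\neq\emptyset$.
\end{dfn}

The condition is visible in the curvature of the mixed Hodge metric. In the formula of Pearlstein and Peters \cite[\S4]{pp}, the holomorphic sectional curvature in a direction $\alpha+\beta$, with $\alpha$ of type $(-1,1)$ and $\beta$ of type $(-1,0)$, contains the positive term $\|[\alpha,\beta]\|^2$. For the extension \eqref{eqn:ext} one has $\alpha=\theta_t$, while $\beta$ is a vector $v\in V^{-1}_s$, and this term is $\|\theta_tv\|^2$. We require that, as a hermitian form in $t$, it have rank at least two.

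\subsection{Examples}\label{ssec:examples}
The classical cases of infinite rank all violate the condition.
\begin{enumerate}
\item For a family of abelian varieties and $\bV=R^1f_*\Q(1)$ we have $V^{-2}=0$.
\item For a Calabi--Yau threefold $V^{-2}$ is a line. On a complete family the dimension in Definition~\ref{dfn:nc} is exactly one for every $v\ne0$. So, by \cite{clemens}, the number $2$ cannot be lowered in the theorem below.
\item The same holds for the primitive third cohomology of abelian threefolds. In dimension $g\ge4$ the situation changes completely, as we shall see in \S\ref{sec:abelian}.
\end{enumerate}

\subsection{Results}\label{ssec:results}
A \emph{cover} of $S$ is an \'etale morphism $S'\to S$ from a connected variety. It need not be finite, so arbitrary ramification is allowed over the points which are left out. We write $\NF(S')$ for the $\Q$-vector space of extensions \eqref{eqn:ext} on $S'$. We say that $\bV$ has \emph{no isotrivial part} if $H^0(S',\bV)=0$ for all covers.

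\begin{enumerate}
\item Our main result is the following.

\begin{thm*}[cf.\ Theorem~\ref{thm:main}]
Let $\bV$ be non-characteristic with no isotrivial part, and put $b=\dim V^{-1}_s$. Then $\dim\NF(S')<4^b$ for every cover $S'$. There is a finite \'etale cover of $S^\circ$ from which all multivalued normal functions are pulled back.
\end{thm*}

In a geometric situation, the image of the Abel--Jacobi map of a very general fiber in the intermediate Jacobian of $\bV$ therefore has rank less than $4^b$ (Corollary~\ref{corr:cycles}). The second assertion reduces questions about arbitrary cycles to the cohomology of subgroups of finite index in $\pi_1(S^\circ)$.

\item Cycles on the powers of a variety involve infinitely many tensor constructions $\bV_\lambda$. Using Gabber's theorem on characteristic varieties, we show that a single generation property of $\theta$ makes \emph{all but finitely many} of the $\bV_\lambda$ non-characteristic (Theorem~\ref{thm:tensor}).

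\item The very general abelian variety in Nori's theorem needs a field of definition of transcendence degree $g(g+1)/2$. In fact an absolute constant is enough, for all powers simultaneously.

\begin{thm*}[cf.\ Theorem~\ref{thm:abelian}]
For every $g\ge4$ there is a principally polarized complex abelian variety $A$ of dimension $g$, defined over a field of transcendence degree at most $133$ over $\Q$, such that
\[
\AJ\bigl(\CH^p_{\rm hom}(A^n)\bigr)\otimes\Q=\AJ\bigl(\CH^p_{\rm alg}(A^n)\bigr)\otimes\Q\qquad\text{for all $n$ and $p$.}
\]
\end{thm*}

\item For hypersurfaces the number of transcendental parameters can be taken independent of the degree.

\begin{thm*}[cf.\ Theorem~\ref{thm:hyper} and Corollary~\ref{corr:gv}]
Let $X$ be smooth and projective of even dimension $n\ge4$, with a very ample line bundle $A$, both defined over $k\subset\C$. For $d\gg0$ there is a linear subsystem of $|A^d|$, defined over $k$ and of dimension at most $2(n+1)^5+2$, on which every multivalued normal function of the vanishing cohomology comes from a primitive Hodge class of $X$. In particular, in each dimension the Green--Voisin theorem holds over fields of bounded transcendence degree.
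\end{thm*}
\end{enumerate}

Specialization arguments such as that of \cite{terasoma} do not yield the last two statements, since a special fiber may acquire new homologically trivial cycles over extensions of its field of definition.

The constants above are surely far from optimal. Our method gives nothing over a curve $S$ unless $V^{-1}=0$. It also gives no information on the kernel of the Abel--Jacobi map, which can have infinite rank modulo algebraic equivalence \cite{fakhruddin}.

\subsection{Structure}
In \S\ref{sec:horizontal} we show that the local horizontal sections form a local system on $S^\circ$. The main theorem is deduced in \S\ref{sec:finite}, and tensor constructions are treated in \S\ref{sec:tensor}. The applications to abelian varieties and to hypersurfaces occupy \S\ref{sec:abelian} and \S\ref{sec:hyper}, which are independent of each other.

\section{Horizontal Sections}\label{sec:horizontal}

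\subsection{Conventions}
Throughout, $S$ is a smooth connected quasi-projective complex variety, and $\bV$ is a polarizable rational variation of Hodge structure of weight $-1$ admitting an integral lattice. Its flat bundle is $(\VV,\nabla)$, with Hodge filtration $\FF^\bullet$. These data are algebraic, and so $S^\circ$ is Zariski open. By transversality we may define the analytic sheaf of \emph{horizontal sections}
\[
\NN=\ker\bigl(\nabla:\VV/\FF^0\to\Omega^1_S\otimes\VV/\FF^{-1}\bigr).
\]
Since $V_\R\cap F^0=0$, it contains the local system $\bV_\R$.

Let $\nu\in\NF(S')$. Locally we can lift $1\in\Q(0)$ to a flat rational section $e_\Q$ of $\mathbb E$ and to a holomorphic section $e_F$ of its $\FF^0$. Then $\tilde\nu=e_\Q-e_F$ is a section of $\NN$, well defined modulo $\bV_\Q$, which determines $\nu$. It extends to the universal covering space of $S'$, and the cocycle $\gamma\mapsto\gamma\tilde\nu-\tilde\nu$ represents the class $[\nu]\in H^1(S',\bV)$ of \eqref{eqn:ext}. We recall the following standard fact, see \cite{saito}.

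\begin{lemma}\label{lemma:class}
If $\bV$ has no isotrivial part, then $\nu\mapsto[\nu]$ is injective, and so is the pull back $\NF(S')\to\NF(S'')$ to a cover $S''$ of $S'$.
\end{lemma}
\begin{proof}
If $[\nu]=0$, then $H^0(S',\mathbb E)$ maps isomorphically to $\Q$. By the theorem of the fixed part \cite{sz} it is a subvariation, so $\nu=0$. The image of $\pi_1(S'')$ has finite index in $\pi_1(S')$, and hence pull back is injective on $H^1$.
\end{proof}

\subsection{A System of Finite Type}
Put $b=\dim V^{-1}_s$ and $c=\dim V_{\C,s}/F^{-1}$, so that $\bV$ has rank $2(b+c)$.

\begin{prop}\label{prop:local}
Let $m=\dim S$. The restriction of $\NN$ to $S^\circ$ is a local system of complex vector spaces of rank at most $c+\binom{b+m-1}{m}$.
\end{prop}
\begin{proof}
Choose coordinates near $s\in S^\circ$ and a holomorphic frame of $\VV$ adapted to $\FF^\bullet$. A section of $\VV/\FF^0$ becomes a pair $(u,u')$, with $u$ in $\FF^{-1}/\FF^0$ and $u'$ in $\VV/\FF^{-1}$. It is horizontal if and only if
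\begin{equation}\label{eqn:system}
\partial_iu'+B_iu'+\theta_iu=0,\qquad i=1,\dots,m,
\end{equation}
for certain holomorphic matrices $B_i$. No derivative of $u$ occurs here. However, if we cross-differentiate and use \eqref{eqn:system} to eliminate the first derivatives of $u'$, we find
\begin{equation}\label{eqn:prolong}
\theta_i\,\partial_ju-\theta_j\,\partial_iu=\text{an $\OO$-linear expression in $(u,u')$}.
\end{equation}

Let $\MM$ be the $\mathcal D$-module generated by the components of $u$ and $u'$ subject to \eqref{eqn:system}, so that $\NN=\mathcal Hom_{\mathcal D}(\MM,\OO)$. Filter $\MM$ by the order of differential operators. By \eqref{eqn:system} and \eqref{eqn:prolong}, $\gr\MM$ is a quotient of $\OO^c\oplus Q$, where $Q$ is the graded $\OO[\xi_1,\dots,\xi_m]$-module generated by the $b$ components of $u$ with the linear relations
\[
\xi_j\,\theta_iu-\xi_i\,\theta_ju=0 .
\]
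For $0\ne\xi\in T^*_sS$, a vector $v\in V^{-1}_s$ solves these equations exactly when $\theta_tv=0$ for all $t\in\ker\xi$. By hypothesis this forces $v=0$. Hence the fiber $Q(s)$ is supported at $\xi=0$ and has finite dimension. By Nakayama's lemma, $\MM$ is generated over $\OO$ near $s$ by $c+\dim Q(s)$ elements. An $\OO$-coherent $\mathcal D$-module is a flat vector bundle, so $\NN$ is a local system of rank at most $c+\dim Q(s)$.

It remains to bound $\dim Q(s)$, and we may assume $b>0$. The relations are sections which generate the bundle $\OO(1)^b$ on $\bP^{m-1}$, and so $b+m-1$ general linear combinations of them still generate it. Thus $Q(s)$ is a quotient of the cokernel of a $b\times(b+m-1)$ matrix of linear forms in $m$ variables, and this cokernel has finite length. It is then resolved by the Buchsbaum--Rim complex \cite{br}, and its length is the degree $\binom{b+m-1}{m}$ of the corresponding generic determinantal variety.
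\end{proof}

\section{The Finiteness Theorem}\label{sec:finite}

\subsection{Normal Functions}
To remove the dimension of $S$ from the bound we use:

\begin{lemma}\label{lemma:cut}
Suppose that $s\in S^\circ$ and $\dim S\ge b+1$. Then the condition of Definition~\ref{dfn:nc} still holds if $T_sS$ is replaced by a general subspace of dimension $b+1$.
\end{lemma}
\begin{proof}
Fix $v\neq0$ and let $r\ge2$ be the rank of $t\mapsto\theta_tv$. The tuples $(t_0,\dots,t_b)$ for which the vectors $\theta_{t_i}v$ span at most a line form a subvariety of codimension $b(r-1)\ge b$. Since $[v]$ varies in $\bP^{b-1}$, a general tuple lies in none of these.
\end{proof}

\begin{thm}\label{thm:main}
Let $\bV$ be non-characteristic with no isotrivial part.
\begin{enumerate}
\item For every cover $S'\to S$ we have $\dim\NF(S')<4^b$.
\item There is a finite \'etale cover $\tilde S\to S^\circ$ such that $\NF(\tilde S)\to\NF(S')$ is bijective for every cover $S'\to\tilde S$.
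\end{enumerate}
\end{thm}
\begin{proof}
(1) Let $\nu_1,\dots,\nu_r\in\NF(S')$ be linearly independent. By Lemma~\ref{lemma:class}, so are their classes. If $\dim S'>b+1$, replace $S'$ by a general linear section of dimension $b+1$. Its fundamental group surjects onto that of $S'$ \cite[Part II, \S5.1]{gm}, so the classes stay independent. By Lemma~\ref{lemma:cut} the variation stays non-characteristic. So we may suppose that $m=\dim S'\le b+1$.

Let $s$ be a non-characteristic point of $S'$. We claim that the germs $\tilde\nu_i$ are linearly independent over $\R$ in $\NN_s/V_{\R,s}$. Indeed, a relation $\sum a_i\tilde\nu_i=x$ with $a_i\in\R$ and $x\in V_{\R,s}$ persists on the universal covering space. Taking monodromy, we find that the cocycle of $\sum a_i[\nu_i]$ is $\gamma\mapsto\gamma x-x$. Hence $\sum a_i[\nu_i]=0$ in $H^1(S',\bV)\otimes\R$, and all $a_i$ vanish. By Proposition~\ref{prop:local},
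\[
r\le2c+2\binom{b+m-1}{m}-2(b+c)\le2\binom{2b}{b+1}-2b<4^b .
\]

(2) By (1), there is a finite \'etale cover $\tilde S\to S^\circ$ for which $\dim\NF(\tilde S)$ is maximal. Let $S'\to\tilde S$ be a cover and $\nu\in\NF(S')$. The image $\Gamma$ of $\pi_1(S')$ has finite index in $\pi_1(\tilde S)$. It defines a finite \'etale cover $S''\to\tilde S$ through which $S'$ factors.

By Proposition~\ref{prop:local}, $\NN$ is a local system on all of $S''$. The class of the germ $\tilde\nu$ in the stalk of $\NN/\bV_\Q$ is fixed by $\pi_1(S')$, and therefore by $\Gamma=\pi_1(S'')$. So it extends to a global section of $\NN/\bV_\Q$ on $S''$. This section defines an extension of variations \eqref{eqn:ext} on $S''$ which pulls back to $\nu$. It is admissible, because admissibility can be tested at the general points of the boundary divisors and after a finite base change \cite{kashiwara}. Thus $\nu$ comes from $\NF(S'')$, which equals $\NF(\tilde S)$ by Lemma~\ref{lemma:class} and maximality.
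\end{proof}

Every cover of $S$ is dominated by a cover of $\tilde S$, and removing a subvariety of codimension two does not change the fundamental group. We obtain:

\begin{corr}\label{corr:purity}
If moreover $S-S^\circ$ has codimension at least two, there is a subgroup $\Gamma\subset\pi_1(S)$ of finite index such that $\NF(S')$ embeds in $H^1(\Gamma,V_\Q)$ for every cover $S'\to S$.
\end{corr}

\subsection{Algebraic Cycles}
Let $f:\mathcal X\to S$ be smooth and projective, defined over a countable algebraically closed field $k\subset\C$. A point $s\in S(\C)$ is \emph{$k$-generic} if it lies in no proper closed subvariety defined over $k$. Let $\bV$ be a direct summand of $R^{2p-1}f_*\Q(p)$, and let
\[
\AJ_{\bV}:\CH^p_{\rm hom}(X_s)\otimes\Q\to V_{\C,s}/(F^0+V_{\Q,s})
\]
be the corresponding component of the Abel--Jacobi map.

\begin{corr}\label{corr:cycles}
Let $s$ be $k$-generic. Any finite set of elements in the image of $\AJ_\bV$ consists of values of normal functions on a common cover, at a common point over $s$. If $\bV$ is non-characteristic with no isotrivial part, the image has dimension less than $4^b$.
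\end{corr}
\begin{proof}
Finitely many cycles on $X_s$ are defined over a finitely generated subfield of $\C$ containing $k(S)$. So they spread out over a $k$-variety $B$ which is smooth over $S$, and they are the fibers at a $k$-generic point $y\in B(\C)$ over $s$. Restrict them to a locally closed subvariety of $B_\C$ through $y$ which is connected and \'etale over $S$. The resulting normal functions are admissible \cite{saito}. The last assertion follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Tensor Constructions}\label{sec:tensor}

Let $\eg$ be a complex semisimple Lie algebra and $h\in\eg$ a semisimple element. For a finite dimensional representation $M$ we let $M_j$ be the $j$-eigenspace of $h$. The next definition is modeled on the Lie algebras of Looijenga and Lunts \cite{ll}.

\begin{dfn}
A subspace $H\subset\eg_{-2}$ is \emph{generating} if there is an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $f\in H$ such that $e$ and $H$ generate $\eg$ as a Lie algebra.
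\end{dfn}

\begin{prop}\label{prop:gabber}
Up to isomorphism, there are only finitely many irreducible finite dimensional representations $M$ in which some nonzero $v\in M_{-1}$ is annihilated by some generating subspace.
\end{prop}
\begin{proof}
Let $H$ and $(e,h,f)$ be as in the definition, and suppose $Hv=0$. Then $v$ is a lowest weight vector of weight $-1$ for the triple, so $e^2v=0$. Hence $M$ is a quotient of $U(\eg)/I$, where $I$ is the left ideal generated by $H$ and $e^2$.

By Gabber's theorem \cite{gabber}, the radical of $\gr I\subset\operatorname{Sym}\eg$ is closed under the Poisson bracket. It contains $H$ and $e$, and so it contains $\eg$. Therefore $U(\eg)/I$ has finite dimension.

This dimension is bounded independently of $(e,H)$. To see this, note that the pairs $(e,H)$ in question form a constructible set $B$. Let $U_\bullet$ be the standard filtration of $U(\eg)$, and let $B_{i,j}\subset B$ be the constructible subset on which
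\[
U_{i+1}\subset U_i+U_j\cdot H+U_j\cdot e^2 .
\]
On $B_{i,j}$ the image of $U_i$ in $U(\eg)/I$ is a submodule containing $1$, so $\dim U(\eg)/I\le\dim U_i$. We have just shown that the countably many $B_{i,j}$ cover $B$. Since $\C$ is uncountable, finitely many of them do. Thus $\dim M$ is bounded, which leaves finitely many possibilities for $M$.
\end{proof}

Now suppose that the monodromy group of $\bV$ is Zariski dense in $\Sp(V)$. Take $\eg=\mathfrak{sp}(V_{\C,s})$ and let $h$ act on the Hodge component $V^j_s$ by $2j+1$, so that $\theta$ maps $T_sS$ to $\eg_{-2}$. An irreducible representation $M$ of $\Sp(V)$ with highest weight $\lambda$, where $|\lambda|$ is odd, gives after a Tate twist a variation $\bV_\lambda$ of weight $-1$ with no isotrivial part. Its piece $\gr_F^{-1}$ is $M_{-1}$, and $\theta$ acts through $\eg$. So Proposition~\ref{prop:gabber} and Theorem~\ref{thm:main} give:

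\begin{thm}\label{thm:tensor}
Suppose that, at one point $s$, the image of every hyperplane of $T_sS$ is generating. Then $\bV_\lambda$ is non-characteristic for all $\lambda$ outside a finite set depending only on the Hodge numbers of $\bV$. For these $\lambda$ the multivalued normal functions of $\bV_\lambda$ have finite rank.
\end{thm}

For abelian varieties of dimension $g\ge12$, six general moduli are enough for the hypothesis to hold; see Lemma~\ref{lemma:generating}.

\section{Special Case: Abelian Varieties}\label{sec:abelian}

In this section $\eg=\mathfrak{sp}_{2g}(\C)$ with $g\ge4$. For a symmetric $g\times g$ matrix $A$ put
\[
e_A=\begin{pmatrix}0&A\\0&0\end{pmatrix},\qquad
h_A=\begin{pmatrix}A&0\\0&-A\end{pmatrix},\qquad
f_A=\begin{pmatrix}0&0\\A&0\end{pmatrix},
\]
and let $h=h_{\mathbf 1}$. Via $A\mapsto f_A$ we identify $\ep=\eg_{-2}$ with the space of symmetric matrices, on which the centralizer $\GL_g$ of $h$ acts by congruence. This is the tangent space to the moduli space of principally polarized abelian varieties.

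We call a subspace $T\subset\ep$ \emph{good} if $\dim Tv\ge2$ for every irreducible representation $M$ other than the standard one and every nonzero $v\in M_{-1}$. This property is $\GL_g$-invariant and passes to larger subspaces.

\subsection{A Good Subspace of Bounded Dimension}
In the next two lemmas, $M$ is any finite dimensional representation and $v\in M_{-1}$.

\begin{lemma}\label{lemma:jordan}
There is a subspace $T_0\subset\ep$ of dimension at most $6$, containing $\mathbf 1$ and independent of $M$, such that $T_0v=0$ implies $\ep v=0$.
\end{lemma}
\begin{proof}
We first show that if $\mathbf 1$, $C$ and $C^2$ annihilate $v$, then so do all powers of $C$. Write $e_j,h_j,f_j$ for the three elements attached to $C^j$. They satisfy
\[
[e_i,f_j]=h_{i+j},\qquad[h_i,e_j]=2e_{i+j},\qquad[h_i,f_j]=-2f_{i+j}.
\]
Put $w=e_0v$. Since $f_0v=0$ and $h_0v=-v$, we have $e_0w=0$. Moreover $f_iw=-h_iv$ for $i\le2$. Hence
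\[
0=f_1e_0w=-h_1w-e_0h_1v=-2h_1w+2e_1v .
\]
Applying $f_1$ to the relation $e_1v=h_1w$ gives $-h_2v=-h_1^2v-2h_2v$, that is,
\begin{equation}\label{eqn:identity}
(h_2+h_1^2)\,v=0 .
\end{equation}
If $f_jv=f_{j+1}v=0$, then applying $f_j$ to \eqref{eqn:identity} gives $(2+4)f_{j+2}v=0$. The assertion follows by induction.

Now let $A,B$ be general, and let $T_0$ be spanned by $\mathbf 1$, $A$, $B$, $A^2$, $AB+BA$ and $B^2$. If $T_0v=0$, then $v$ is annihilated by every polynomial in $yA+zB$, and in particular by the adjugate of $P=x\mathbf 1+yA+zB$, for all $x,y,z\in\C$. It remains to see that these adjugates span $\ep$. In other words, the $g(g+1)/2$ entries of $\operatorname{adj}P$ should be linearly independent forms in $x,y,z$.

This is a classical property of symmetric determinantal curves, cf.\ \cite{beauville}. The curve $D=\{\det P=0\}\subset\bP^2$ is smooth, and the cokernel $\LL$ of $P:\OO(-1)^g\to\OO^g$ is a line bundle on $D$ with $H^0(\LL)=\C^g$ and $H^1(\LL(-1))=0$. The adjugate induces an isomorphism $\LL^2\cong\OO_D(g-1)$, under which its entries are the products of the basis sections of $\LL$. The kernel of $H^0(\LL)\otimes\LL\to\LL^2$ is a quotient of $\LL(-1)^g$, so it has no $H^1$. Therefore the entries span $H^0(\OO_D(g-1))$, which has dimension $g(g+1)/2$.
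\end{proof}

\begin{lemma}\label{lemma:blocks}
Let $t\in\ep$ have rank $4m>0$. There is a subspace $T(t)\subset\ep$ of dimension at most $11$, independent of $M$, such that $\dim T(t)v\le1$ implies $tv=0$.
\end{lemma}
\begin{proof}
After a congruence, $t=(\mathbf 1_4\otimes\mathbf 1_m)\oplus0$. Let $T(t)$ be spanned by $t'=0\oplus\mathbf 1_{g-4m}$ and by the matrices $(a\otimes\mathbf 1_m)\oplus0$, with $a$ symmetric of size $4$.

Suppose that $\dim T(t)v\le1$ but $tv\ne0$. Then $xv=\xi(x)\,tv$ for a linear form $\xi$ on $T(t)$ with $\xi(t)=1$. Let $r\ge1$ be maximal with $u=t^rv\neq0$. Since $\ep$ is abelian,
\[
xu=0,\qquad x^rv=\xi(x)^ru\qquad\text{for all }x\in T(t).
\]
The quadratic form $y\mapsto\xi(yy^{\mathsf T}\otimes\mathbf 1_m)$ on $\C^4$ is nonzero. So there is a basis $y_1,\dots,y_4$ such that $\xi$ does not vanish on any of the matrices $t_i=y_iy_i^{\mathsf T}\otimes\mathbf 1_m$. After a further congruence, $t_1,\dots,t_4,t'$ are orthogonal diagonal idempotents with sum $\mathbf 1$. They belong to commuting $\mathfrak{sl}_2$-triples (omit $t'$ if $g=4m$), and
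\[
h=h_{t_1}+\dots+h_{t_4}+h_{t'} .
\]
Since $u\in\ker t_i\cap\operatorname{Im}t_i^r$, all $h_{t_i}$-weights occurring in $u$ are at most $-r$. Since $u\in\ker t'$, all its $h_{t'}$-weights are at most $0$. But $u$ has $h$-weight $-1-2r$. Hence $-1-2r\le-4r$, which is impossible for $r\ge1$.
\end{proof}

\begin{prop}\label{prop:good}
There is a good subspace of dimension at most $132$. In particular, $\ep$ is good.
\end{prop}
\begin{proof}
The space $T_0$ has a basis of invertible matrices. Let $m=\lfloor g/4\rfloor$, so that $g<8m$. After diagonalization, an invertible symmetric matrix is a sum of two matrices of rank $4m$, supported on the first and on the last $4m$ coordinates. So $T_0$ is contained in the span of at most $12$ matrices $t$ of rank $4m$. Let $T$ be the sum of the corresponding spaces $T(t)$.

Let $M$ be irreducible with highest weight $\lambda$, and let $0\neq v\in M_{-1}$ satisfy $\dim Tv\le1$. By Lemma~\ref{lemma:blocks} we have $T_0v=0$, and by Lemma~\ref{lemma:jordan} we have $\ep v=0$. The vectors annihilated by $\ep$ form the lowest eigenspace $M_{-|\lambda|}$ of $h$. Hence $|\lambda|=1$, and $M$ is the standard representation.
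\end{proof}

\begin{rmq}
With three blocks in place of four, the last inequality in the proof of Lemma~\ref{lemma:blocks} allows $r=1$. This is what happens for abelian threefolds in \S\ref{ssec:examples}.
\end{rmq}

\subsection{General Subspaces}
Being good is a conjunction of infinitely many open conditions. To reduce these to finitely many we use Proposition~\ref{prop:gabber}.

\begin{lemma}\label{lemma:generating}
Let $g\ge12$, and let $T\subset\ep$ be a general subspace of dimension $q\ge6$. Then every hyperplane $H\subset T$ is generating.
\end{lemma}
\begin{proof}
We first establish three properties which hold for all hyperplanes $H$ at once.

(a) \emph{$H$ contains an invertible matrix.} Indeed, by Bertini's theorem $\det|_T$ is irreducible of degree $g$.

(b) \emph{There are $A,C\in H$, with $A$ invertible, such that $\det(C-zA)$ has a simple root.} The coefficients of the characteristic polynomial are $g$ forms on $\ep$ with no common zero among the nonzero diagonal matrices. So all fibers of the map they define have codimension $g$. Monic polynomials of degree $g$ without simple root depend on at most $g/2$ parameters. Hence the pairs $(A,C)$ with $A$ invertible and no simple root form a subset $Z\subset\ep^2$ of codimension at least $3$. The group $\GL(\ep)$ acts transitively on independent pairs, and the dependent pairs have codimension $q-1$ in $T^2$. So $Z\cap T^2$ has codimension at least $3$ in $T^2$ for general $T$. Since $H^2$ has codimension $2$, (b) follows from (a).

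(c) \emph{There are no subspaces $E,E'\subset\C^g$ of dimensions $a$ and $g-a$, with $0<a<g$, which are orthogonal for all forms in $H$.} The kernel of $E\otimes E'\to\operatorname{Sym}^2\C^g$ is $\Lambda^2(E\cap E')$. So such a pair imposes $l\ge a(g-a)/2$ linear conditions on $\ep$; in particular $l\ge6$. The subspaces $T$ on which these conditions have rank at most one have codimension $(q-1)(l-1)>4l$ in the Grassmannian. The pairs $(E,E')$ depend on only $2a(g-a)\le4l$ parameters, and (c) follows.

After a congruence we may assume that $A=\mathbf 1$ in (b). Let $\mathfrak l$ be the Lie algebra generated by $e_{\mathbf 1}$ and $H$, and put $J=\mathfrak l\cap\ep$. For $B\in J$, the algebra $\mathfrak l$ also contains $h_B$ and $e_B$. Since $[h_B,f_{B'}]=-f_{BB'+B'B}$, the space $J$ is closed under the product $B\circ B'=BB'+B'B$. So it contains all polynomials in $C$, and hence a projector $uu^{\mathsf T}$ with $u^{\mathsf T}u=1$.

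Write $x\cdot y=xy^{\mathsf T}+yx^{\mathsf T}$ and let $E=\{x\in\C^g\mid u\cdot x\in J\}$. Then $u\in E$, and for $B\in J$ the identity $B\circ uu^{\mathsf T}=u\cdot Bu$ shows that $Bu\in E$. For $x,y\in E\cap u^\perp$ we have
\[
(u\cdot x)\circ(u\cdot y)=x\cdot y+2(x^{\mathsf T}y)\,uu^{\mathsf T},
\]
and so $x\cdot y\in J$ for all $x,y\in E$. Finally, $B\circ(u\cdot x)=Bu\cdot x+u\cdot Bx$ shows that $BE\subset E$ for all $B\in J$. Thus $E$ and $E^\perp$ are orthogonal for all forms in $H$, and (c) gives $E=\C^g$. Hence $J=\ep$ and $\mathfrak l=\eg$.
\end{proof}

\begin{prop}\label{prop:open}
Let $g\ge16$. There is a $\GL_g$-invariant closed subset of codimension at least two in $\Grass(133,\ep)$ outside of which all subspaces are good.
\end{prop}
\begin{proof}
By Lemma~\ref{lemma:generating} and Proposition~\ref{prop:gabber}, there is a dense open subset of $\Grass(132,\ep)$ on which goodness needs to be tested for only finitely many $M$. For each of them the condition is open, and it is non-empty by Proposition~\ref{prop:good}. So there is a dense open set $\mathcal U\subset\Grass(132,\ep)$ of good subspaces, which we may take to be $\GL_g$-invariant.

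The subspaces of dimension $133$ containing a member of $\mathcal U$ are good, and they form an invariant open set. Since $\dim\ep\ge136$, this set contains a complete curve, namely a pencil through a fixed member of $\mathcal U$. Every nonzero effective divisor on a Grassmannian is ample, and so the complement contains no divisor.
\end{proof}

\subsection{Linear Sections of the Moduli Space}
Let $\mathcal A_g$ be the connected moduli space of principally polarized abelian varieties with a symplectic level $3$ structure. Fix a locally closed embedding of $\mathcal A_g$ into a projective space over $\bar\Q$.

\begin{thm}\label{thm:abelian}
Let $g\ge4$, and let $S\subset\mathcal A_g$ be a general linear section of dimension $\min(133,\,g(g+1)/2)$, defined over $\bar\Q$.
\begin{enumerate}
\item If $|\lambda|\ge3$ is odd, then $\bV_\lambda$ has no nonzero normal function on any cover of $S$.
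\item If $A$ is the fiber at a $\bar\Q$-generic point of $S$, then for all $n$ and $p$
\[
\AJ\bigl(\CH^p_{\rm hom}(A^n)\bigr)\otimes\Q=\AJ\bigl(\CH^p_{\rm alg}(A^n)\bigr)\otimes\Q .
\]
\end{enumerate}
\end{thm}
\begin{proof}
(1) For $g\le15$ we have $S=\mathcal A_g$, and all tangent spaces are good by Proposition~\ref{prop:good}. Let $g\ge16$. The tangent bundle of $\mathcal A_g$ is the symmetric square of the dual Hodge bundle. So Proposition~\ref{prop:open} defines a closed subset of its Grassmann bundle which has codimension at least two in each fiber. The map sending a transversal linear section through a given point to its tangent space there is smooth. A dimension count then shows that, for general $S$, the space $T_sS$ is good for all $s$ outside a subvariety of codimension at least two. By the Lefschetz theorem for quasi-projective varieties \cite[Part II, \S5.1]{gm}, a general $S$ is smooth and connected with $\pi_1(S)=\pi_1(\mathcal A_g)$. All this holds on a dense Zariski open set of linear sections, which contains points over $\bar\Q$.

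Thus Corollary~\ref{corr:purity} applies to each $\bV_\lambda$. The normal functions on any cover embed in $H^1(\Gamma,V_\lambda)$ for some subgroup $\Gamma\subset\Sp_{2g}(\Z)$ of finite index. By Raghunathan's theorem \cite{rag}, this group vanishes for $g\ge2$ and every non-trivial irreducible $V_\lambda$.

(2) The variation $H^{2p-1}(A_s^n,\Q(p))$ is a direct sum of variations $\bV_\lambda$ with $|\lambda|$ odd. By (1) and Corollary~\ref{corr:cycles}, only the components with $|\lambda|=1$ can carry a non-torsion Abel--Jacobi invariant. Each of these is the image of an $\Sp_{2g}$-equivariant map from $H^1(A,\Q(1))$. By classical invariant theory such a map is a polynomial in divisor classes on $A\times A^n$, so it is induced by an algebraic correspondence. This correspondence takes $\operatorname{Pic}^0(A)\otimes\Q$ to algebraically trivial cycles, whose Abel--Jacobi invariants fill the given component.
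\end{proof}

\section{Another Application: Hypersurface Sections}\label{sec:hyper}

Let $X$ be a smooth connected projective variety of dimension $n=2p\ge4$ with canonical bundle $K$, and let $A$ be very ample. Put $L=A^d$ with $d\gg0$. Over the set $U\subset|L|$ of smooth members $Y$ we have the variation $\bV=H^{n-1}_{\rm van}(Y,\Q(p))$.

\subsection{A Small Non-Characteristic System}
Write $d=d_0+\dots+d_4$ with $d_i\in\{m,m+1\}$ and $m=\lfloor d/5\rfloor$. Choose a subspace $W_0\subset H^0(A^{d_0})$ of dimension $2n+2$ which embeds $X$. For $1\le i\le4$ choose a base point free subspace $W_i\subset H^0(A^{d_i})$ of dimension $n+1$. The product
\[
W=W_0\,W_1\cdots W_4\subset H^0(L)
\]
has dimension at most $2(n+1)^5$.

\begin{lemma}\label{lemma:regular}
Let $G\subset H^0(A^{d_i})$ be a subspace whose base scheme $Z$ is finite or empty, and let $e\ge(p-1)d$. Then $G\cdot H^0(K\otimes A^e)=H^0(K\otimes A^{e+d_i}\otimes\mathcal I_Z)$.
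\end{lemma}
\begin{proof}
For $m\ge5$ we have $e\ge5(p-1)m>2p(m+1)\ge nd_i$. By Kodaira vanishing, $H^j(K\otimes A^{e-jd_i})=0$ for $1\le j\le n$. The Koszul complex of $G$ is exact off the finite set $Z$, and the usual chase \cite[Appendix B.1]{laz} gives the result.
\end{proof}

\begin{prop}\label{prop:hyper}
Let $P\subset|L|$ be a linear system containing $\bP(W)$. Then the restriction of $\bV$ to $P\cap U$ is non-characteristic at every point.
\end{prop}
\begin{proof}
Let $Y=\{F=0\}$ be a smooth member of $P$. We use the description of the Hodge filtration by the order of the pole \cite[Chap.~6]{voisin2}. The map $\sigma\mapsto\operatorname{Res}(\sigma/F^p)$ induces a surjection $H^0(K\otimes L^p)\to V^0$. Its kernel contains the multiples of $F$, as well as the sections $F^p\,d(\tau/F^{p-1})$ with $\tau\in H^0(\Omega^{n-1}\otimes L^{p-1})$. Sections of $K\otimes L^{p-1}$ give classes in $V^1$ in the same way, and on these $\theta$ acts, up to a nonzero constant, by multiplication.

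Suppose that $0\ne v\in V^{-1}=(V^0)^*$ is annihilated by a hyperplane of the tangent space. Then $v$ defines a nonzero linear form $\ell$ on $H^0(K\otimes L^p)$, and there is a subspace $H\subset W$ of codimension at most one, such that:
\begin{enumerate}
\item[(i)] $\ell$ vanishes on $H\cdot H^0(K\otimes L^{p-1})$;
\item[(ii)] $\ell(\sigma)=0$ whenever $\sigma|_Y=(dF\wedge\tau)|_Y$ for some $\tau\in H^0(\Omega^{n-1}\otimes L^{p-1})$, including $\tau=0$.
\end{enumerate}
Put $N=L^{p-2}\otimes A^{d_0}$. By Lemma~\ref{lemma:regular}, applied four times, there is $w\in W_1\cdots W_4$ such that $\ell'(\sigma)=\ell(w\sigma)$ is a nonzero form on $H^0(K\otimes L\otimes N)$.

The subspace $G=\{u\in W_0\mid uw\in H\}$ has codimension at most one. Since $W_0$ embeds $X$, the base scheme $Z$ of $G$ is empty or a reduced point. By (i) and Lemma~\ref{lemma:regular}, $\ell'$ vanishes on all sections which vanish on $Z$. So $Z$ is a point $x$, and $\ell'$ is a nonzero multiple of evaluation at $x$.

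As $d\gg0$, the bundles $K\otimes N$ and $\Omega^{n-1}\otimes N$ are globally generated. By (ii), $\ell'$ vanishes on $F\cdot H^0(K\otimes N)$, and so $x\in Y$. Since $Y$ is smooth, there is $\eta\in H^0(\Omega^{n-1}\otimes N)$ with $(dF\wedge\eta)(x)\neq0$. By Kodaira vanishing $H^1(K\otimes N)=0$, so $(dF\wedge\eta)|_Y$ extends to a section $\sigma$ of $K\otimes L\otimes N$. Now (ii), with $\tau=w\eta$, gives $\ell'(\sigma)=0$, although $\sigma(x)\ne0$. This is a contradiction.
\end{proof}

\subsection{Normal Functions and Hodge Classes}
The relative cohomology groups $H^n(X,Y;\Q(p))$ form an admissible variation $\mathbb W$ on $U$, with an exact sequence
\begin{equation}\label{eqn:relative}
0\to\bV\to\mathbb W\to H^n_{\rm prim}(X,\Q(p))\to0 .
\end{equation}
Pulling it back along a primitive Hodge class $\zeta$ gives a normal function $\nu_\zeta$. Its class is $\delta(\zeta)$, where $\delta$ is the connecting homomorphism of \eqref{eqn:relative}.

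\begin{thm}\label{thm:hyper}
Suppose that $X$ and $A$ are defined over a subfield $k\subset\C$. For $d\gg0$ there is a linear system $P\subset|A^d|$ over $k$, of dimension at most $2(n+1)^5+2$, whose general member is smooth and which has the following property. For every cover $S'$ of $S=P\cap U$, the map $\zeta\mapsto\nu_\zeta$ is an isomorphism from the space of Hodge classes in $H^n_{\rm prim}(X,\Q(p))$ onto $\NF(S')$.
\end{thm}
\begin{proof}
By Zariski's theorem, $\pi_1(\Pi\cap U)=\pi_1(U)$ for all planes $\Pi\subset|L|$ in a dense open set. Choose such a plane and the space $W$ over $k$, and let $P$ be the span of $\Pi$ and $\bP(W)$. A general plane in $P$ computes both $\pi_1(S)$ and $\pi_1(U)$, so $\pi_1(S)=\pi_1(U)$.

Let $U'\to U$ be finite \'etale, with universal hypersurface $\mathcal Y'\subset X\times U'$. Nori's connectivity theorem \cite{nori2} states that
\[
H^j(X\times U',\mathcal Y';\Q)=0\qquad\text{for }j\le2n-2,
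\]
as soon as $d$ exceeds a bound independent of $U'$. Since $H^j(X,Y)=0$ for $j<n$ and $n+1\le2n-2$, the Leray spectral sequence gives $H^0(U',\mathbb W)=H^1(U',\mathbb W)=0$. Hence $H^0(U',\bV)=0$, and $\delta$ is an isomorphism onto $H^1(U',\bV)$. These statements involve only fundamental groups, so they also hold for all finite \'etale covers of $S$. In particular, $\bV|_S$ has no isotrivial part.

By Proposition~\ref{prop:hyper} we have $S^\circ=S$. Let $\tilde S\to S$ be the finite \'etale cover provided by Theorem~\ref{thm:main}, and let $\nu\in\NF(\tilde S)$. Its class is a Hodge class in $H^1(\tilde S,\bV)$, and $\delta$ is an isomorphism of mixed Hodge structures \cite{saito}. So $[\nu]=\delta(\zeta)$ for a unique Hodge class $\zeta$, and $\nu=\nu_\zeta$ by Lemma~\ref{lemma:class}. This proves the assertion for $\tilde S$, and hence for all covers of $\tilde S$. Any cover of $S$ is dominated by one of these, and pull back is injective.
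\end{proof}

\begin{corr}\label{corr:gv}
For each $p\ge2$ there is a constant $c(p)$ with the following property. For every $d\ge2+4/(p-1)$ there is a smooth hypersurface $Y\subset\bP^{2p}$ of degree $d$, defined over a field of transcendence degree at most $c(p)$ over $\Q$, such that the Abel--Jacobi map on $\CH^p_{\rm hom}(Y_\C)$ has torsion image.
\end{corr}
\begin{proof}
For $d\gg0$, apply Theorem~\ref{thm:hyper} and Corollary~\ref{corr:cycles} to $X=\bP^{2p}$, which has no primitive cohomology in degree $2p$, and to a $\bar\Q$-generic member $Y$ of $P$. For the finitely many remaining degrees take a very general hypersurface and use \cite{green}.
\end{proof}

\end{document}
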